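\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1} }{\hfill$\Box$\bigskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\w}{\mathbf{w}}

\begin{document}

\title{Blow-ups in dense $r$-graphs: the dependence on the density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be an $r$-uniform graph on $h$ vertices and $0<\alpha\leq1/2$. Let $G$ be an $r$-uniform graph with $n$ vertices and at least $\alpha n^{h}$ copies of $H$, where $n$ is large. We prove two results.

If $H$ has $r-2$ disjoint vertex sets, each meeting every edge exactly once, then $G$ contains a blow-up of $H$ with $h-1$ parts of size $\lfloor c_{H}(\ln n/\ln(1/\alpha))^{1/(r-1)}\rfloor$ and one part of size $\lceil\sqrt{n}\rceil$. The size of the small parts is optimal up to $c_{H}$. For $r=2$ there is no restriction on $H$, so this determines the dependence on the density in Nikiforov's blow-up theorem.

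For arbitrary $H$ the same holds with the size of the small parts multiplied by $\alpha^{1/(r+1)}$. The previous general bound had order $(\alpha\ln n)^{1/(r-1)}$.
\end{abstract}

Throughout, $r\geq2$ and $H$ is a fixed $r$-graph with vertex set $[h]$ and no isolated vertices. A \emph{copy} of $H$ is an injective edge-preserving map. The \emph{blow-up} $H(s_{1},\ldots,s_{h})$ is obtained by replacing the vertices with disjoint sets of sizes $s_{1},\ldots,s_{h}$, and the edges with complete $r$-partite $r$-graphs.

For which $s$ do $\alpha n^{h}$ copies of $H$ on $n$ vertices force an $H(s,\ldots,s)$? When $H$ is a single edge, Erd\H{o}s \cite{Erd64} found the order $(\ln n)^{1/(r-1)}$. Nikiforov \cite{Nik09} obtained $r-1$ parts of size $\lfloor\alpha(\ln n)^{1/(r-1)}\rfloor$ together with one of size $\lceil n^{1-\alpha^{r-2}}\rceil$, for $r\geq3$ and $(\ln n)^{-1/(r-1)}\leq\alpha\leq r^{-3}$. Recently Mubayi \cite{Mub26} reached the exponent $1/(r-1)$ for every $H$, answering a question of R\"{o}dl and Schacht \cite{RoSc12}. His proof gives $s$ of order $(\alpha\ln n)^{1/(r-1)}$, while random $r$-graphs give an upper bound of order $(\ln n/\ln(1/\alpha))^{1/(r-1)}$.

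This gap has been open even for the triangle. For $r=2$, the bound of Nikiforov \cite{Nik08a,Nik08b} was improved in \cite{RoSc12} and \cite{FLW21}, and then to $\alpha^{1/2+o(1)}\ln n$ by Fox, Wigderson and Zhou \cite{FWZ26}. Gir\~{a}o, Hunter and Wigderson \cite{GHW25} matched the upper bound for triangle-free $H$.

Call $H$ \emph{conical} if it has $r-2$ disjoint vertex sets, each meeting every edge in exactly one vertex. All $2$-graphs and all $r$-partite $r$-graphs are conical. So is the $r$-graph obtained by adding the same $r-2$ new vertices to every edge of a $2$-graph, for example $K_{4}^{(3)}$ minus an edge. We close the gap for all conical $H$:

\begin{theorem}
\label{th1}For every conical $H$ there is $c>0$ with the following property. Let $0<\delta<1$ and $\exp(-c(\delta\ln n)^{1/r})\leq\alpha\leq1/2$. Then every $r$-graph with $n$ vertices and at least $\alpha n^{h}$ copies of $H$ contains an $H(s,\ldots,s,t)$ with
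\[
s=\left\lfloor c\left(\frac{\delta\ln n}{\ln(1/\alpha)}\right)^{1/(r-1)}\right\rfloor,\qquad t=\left\lceil n^{1-\delta}\right\rceil.
\]
\end{theorem}

For the remaining $r$-graphs we improve Mubayi's bound by a power of $\alpha$ that depends only on $r$:

\begin{theorem}
\label{th2}For every $H$ there is $c>0$ with the following property. Let $0<\delta<1$, $0<\alpha\leq1/2$ and $n\geq n_{0}(H,\alpha,\delta)$. Then every $r$-graph with $n$ vertices and at least $\alpha n^{h}$ copies of $H$ contains an $H(s,\ldots,s,t)$ with
\[
s=\left\lfloor c\,\alpha^{1/(r+1)}\left(\frac{\delta\ln n}{\ln(1/\alpha)}\right)^{1/(r-1)}\right\rfloor,\qquad t=\left\lceil n^{1-\delta}\right\rceil.
\]
\end{theorem}

Both results come from a statement about products. Call $M\subset U_{1}\times\cdots\times U_{h}$ an \emph{$H$-set} if $M=\bigcap_{e\in H}M_{e}$, where membership in $M_{e}$ depends only on the coordinates in the edge $e$. If $H$ is a single edge, every subset is an $H$-set. For $0<\alpha\leq1/2$ and an integer $s\geq1$, we consider two cases:
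\begin{itemize}
\item[(a)] $H$ is conical, $s\geq\ln(1/\alpha)$, and $\kappa=\ln(1/\alpha)$;
\item[(b)] $H$ is arbitrary, $s$ is sufficiently large in terms of $H$ and $\alpha$, and $\kappa=\alpha^{-(r-1)/(r+1)}\ln(1/\alpha)$.
\end{itemize}

\begin{theorem}
\label{th3}There is $C=C(H)$ such that the following holds in cases (a) and (b). Let $|U_{1}|=\cdots=|U_{h}|=n$, and let $M\subset U_{1}\times\cdots\times U_{h}$ be an $H$-set with $|M|\geq\alpha n^{h}$. If $C\kappa s^{r-1}\leq\ln n$, then $M$ contains a product $V_{1}\times\cdots\times V_{h}$ with $|V_{i}|=s$ for $i<h$, and $|V_{h}|\geq n\exp(-C\kappa s^{r-1})$.
\end{theorem}

The real work lies in a counting theorem. Choose lists $X_{i}\in U_{i}^{s}$ uniformly and independently, and write $\rho_{s}(M)$ for the probability that every tuple with one entry from each list belongs to $M$.

\begin{theorem}
\label{th4}There is $C=C(H)$ such that the following holds in cases (a) and (b). If $U_{1},\ldots,U_{h}$ are finite nonempty sets and $M\subset U_{1}\times\cdots\times U_{h}$ is an $H$-set of density at least $\alpha$, then
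\[
\rho_{s}(M)\geq\exp(-C\kappa s^{r}).
\]
\end{theorem}

\subsubsection*{Remarks}

\begin{itemize}
\item[-] For fixed $\delta$, the value of $s$ in Theorem \ref{th1} has the right order in both $n$ and $\alpha$. Fix $\alpha\leq1/4$ and take a random $r$-graph with edge probability $(2\alpha)^{1/e(H)}$. With high probability it has at least $\alpha n^{h}$ copies of $H$. The expected number of its complete $r$-partite subgraphs with parts of size $s$ is at most $n^{rs}(2\alpha)^{s^{r}/e(H)}$, which tends to $0$ if $s^{r-1}\geq4re(H)\ln n/\ln(1/\alpha)$.

\item[-] For a single edge, $\delta=\alpha^{r-2}$ and small $\alpha$, Theorem \ref{th1} gives the same $t$ as \cite{Nik09}, with a larger $s$ and in a wider range. That special case already follows from the classical convexity argument. What is new is the dependence on $\alpha$ when $H$ is not $r$-partite.

\item[-] By Theorem \ref{th4}, triangle density $\alpha\leq1/2$ forces the homomorphism density of $K_{s,s,s}$ to be at least $\alpha^{Cs^{2}}$ for every $s\geq\ln(1/\alpha)$. This density problem was studied by Shapira and Yuster \cite{ShYu10}.

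\item[-] We do not know whether Theorem \ref{th1} holds for all $H$; the first open case is $K_{4}^{(3)}$. Also, the number $n_{0}$ in Theorem \ref{th2} comes from a regularity argument and is very large.

\item[-] In case (a), the functional $\Lambda$ below is an analytic form of the energy in \cite{FWZ26}. The bound (\ref{mom}) is modelled on the sifting argument of Kelley and Lyu \cite{KeLy25}. The idea of deriving a lower tail from upper moments is due to Kelley and Meka \cite{KeMe23}, and was developed for graphs in \cite{KLM24,FHHK24}. Our main new step is to apply these ideas to the two-dimensional marginals of a maximizer of $\Lambda$. All these marginals are regular and pseudorandom at once.

\item[-] In case (b), the use of (\ref{hol}) together with a count of patterns is Mubayi's idea \cite{Mub26}. We iterate it, one part at a time. Saving a sparsest edge and ordering the vertices by weighted degree were used for $2$-graphs in \cite{FLW21,FWZ26}. Claim \ref{cl2} is a standard energy increment, cf.\ \cite{Tao06}.
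\end{itemize}

\subsubsection*{Proofs}

We begin by fixing notation. Constants in $O(\cdot)$ depend only on $H$. We write $\pi$ for the uniform probability measure on any finite set, and $\E_{\pi}$ for the corresponding mean.

Call $M\subset U_{1}\times\cdots\times U_{k}$ \emph{pairwise} if it is an intersection of sets, each depending on at most two coordinates. For such $M$ and $\w=(w_{1},\ldots,w_{s})\in U_{k}^{s}$, the set
\[
M_{\w}=\{x\in U_{1}\times\cdots\times U_{k-1}:(x,w_{i})\in M\text{ for all }i\in[s]\}
\]
is again pairwise.

Given $s$, put $q=4^{h}s$ and $p=q/(q-1)$, and let
\[
\Lambda(M)=\max\left\{\E_{\pi}\,\one_{M}(x)f_{1}(x_{1})\cdots f_{k}(x_{k}):f_{i}\geq0,\ \E_{\pi}f_{i}^{p}=1\right\}.
\]
Then $\pi(M)\leq\Lambda(M)\leq1$, and $\Lambda(M)=\pi(M)^{1/q}$ if $k=1$.\bigskip

\begin{proof}[Proof of Theorem \ref{th4}, case (a)]
The key point is that choosing a whole list changes $\ln\Lambda$ by only a constant factor.

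\begin{claim}
\label{cl1}Let $2\leq k\leq h$, $L\geq h$ and $s\geq2^{h+2}L$. Let $M\subset U_{1}\times\cdots\times U_{k}$ be pairwise, with $\Lambda(M)\geq e^{-L}$. Then a uniformly random $\w\in U_{k}^{s}$ satisfies $\Lambda(M_{\w})\geq\exp(-2^{h+3}L)$ with probability at least $e^{-2qsL}$.
\end{claim}

\emph{Proof} We proceed in four steps.\smallskip

\emph{Step 1: a change of measure.} Let $f_{1},\ldots,f_{k}$ attain $\Lambda=\Lambda(M)$. Let $F_{i}(x_{i})$ be the uniform mean of $\one_{M}\prod_{j\neq i}f_{j}$ over the coordinates other than $x_{i}$, so that $0\leq F_{i}\leq1$. Since $f_{i}$ maximizes $\E_{\pi}F_{i}f_{i}$, the equality case of H\"{o}lder's inequality gives $F_{i}=\Lambda f_{i}^{p-1}$. As $p=q(p-1)$, it follows that
\begin{equation}
f_{i}^{p-1}\leq e^{L},\qquad f_{i}^{p}\leq e^{qL}.\label{sup}
\end{equation}
It also follows that the probability measure $\mu=\Lambda^{-1}\one_{M}f_{1}\cdots f_{k}\,\pi$ has marginals $\mu_{i}=f_{i}^{p}\pi$.

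Within the proof of this claim, unless $\pi$ is indicated, all variables are independent, those in $U_{i}$ have law $\mu_{i}$, and norms refer to these laws. Variables in $U_{k}$ are denoted by $w$.

The density of $\mu$ with respect to $\mu_{1}\times\cdots\times\mu_{k}$ is $\phi=\Lambda^{-1}\one_{M}\prod_{i}f_{i}^{1-p}$. Since $\E f_{i}^{q(1-p)}=\pi(f_{i}>0)\leq1$, we have $\|\phi\|_{q}\leq e^{L}$. Let $N$ be the projection of $M$ to the first $k-1$ coordinates. Then $1=\E\,\phi\one_{N}\leq e^{L}(\E\one_{N})^{1/p}$, and so
\begin{equation}
\E\one_{N}\geq e^{-2L}.\label{proj}
\end{equation}

For $j<k$, let $a_{j}(x_{j},w)$ be the mean of $\phi$ over the other $k-2$ coordinates; set $a_{j}=0$ off the support of $\mu_{j}\times\mu_{k}$. For $x$ in the support of $\mu_{j}$ we have
\begin{equation}
\E_{w}a_{j}(x,w)=1,\qquad\text{and also}\qquad\|a_{j}\|_{q}\leq e^{L}.\label{reg}
\end{equation}
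Given $u,v\geq0$, replace $f_{j}$ by $f_{j}u$ and $f_{k}$ by $f_{k}v$. The maximality of $\Lambda$ gives $\E\,a_{j}(x,w)u(x)v(w)\leq\|u\|_{p}\|v\|_{p}$. By duality,
\begin{equation}
\left\|\E_{w}a_{j}(\cdot,w)v(w)\right\|_{q}\leq\|v\|_{p}.\label{hyp}
\end{equation}

\emph{Step 2: upper bounds for common neighborhoods.} Take any indices $j_{1},\ldots,j_{\ell}<k$, with repetitions allowed. For independent $y_{i}\in U_{j_{i}}$, put $v_{y}(w)=\prod_{i\leq\ell}a_{j_{i}}(y_{i},w)$. We show by induction on $\ell$ that
\begin{equation}
\left(\E_{y}\|v_{y}\|_{p}^{b}\right)^{1/b}\leq e^{\ell(\ell+1)L/q}\qquad\text{for }1\leq b\leq q/2^{\ell}.\label{mom}
\end{equation}
This is trivial for $\ell=0$. For $\ell\geq1$, let $v'$ be the product of the first $\ell-1$ factors of $v_{y}$. As $2b\leq q$, inequality (\ref{hyp}) gives $\E_{y_{\ell}}\|v_{y}\|_{1}^{2b}\leq\|v'\|_{p}^{2b}$. Hence, by the induction hypothesis,
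\[
\left(\E_{y}\|v_{y}\|_{1}^{2b}\right)^{1/(2b)}\leq e^{\ell(\ell-1)L/q}.
\]
As $2\ell\leq2^{\ell}\leq q$, H\"{o}lder's inequality and (\ref{reg}) give $\E_{y}\|v_{y}\|_{2}^{2}\leq e^{2\ell L}$. Now use $\|v\|_{p}\leq\|v\|_{1}^{1-2/q}\|v\|_{2}^{2/q}$, followed by the inequalities of Cauchy--Schwarz and Jensen:
\[
\left(\E_{y}\|v_{y}\|_{p}^{b}\right)^{1/b}\leq\left(\E_{y}\|v_{y}\|_{1}^{2b}\right)^{(1-2/q)/(2b)}\left(\E_{y}\|v_{y}\|_{2}^{2}\right)^{1/q}\leq e^{\ell(\ell+1)L/q}.
\]
This proves (\ref{mom}). Since $\ell(\ell+1)\leq2^{\ell+1}$ and $q=4^{h}s$, we deduce that
\begin{equation}
\E_{y}\|v_{y}\|_{1}^{b}\leq\E_{y}\|v_{y}\|_{p}^{b}\leq e^{2L}\qquad\text{for }\ell\leq2h-2,\ 1\leq b\leq2s.\label{mom2}
\end{equation}

\emph{Step 3: a lower bound for common neighborhoods.} Put $d_{0}=1$ and $d_{j}(x)=\E_{w}\prod_{i\leq j}a_{i}(x_{i},w)$. Fix $1\leq j<k$, write $y=(x_{1},\ldots,x_{j-1})$ and $v_{y}(w)=\prod_{i<j}a_{i}(x_{i},w)$, and define two functions of $w_{1},\ldots,w_{2s}$ by
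\[
P=\E_{x}\prod_{i=1}^{2s}\bigl(2-a_{j}(x,w_{i})\bigr),\qquad Q=\E_{y}\prod_{i=1}^{2s}v_{y}(w_{i}).
\]
Since $2d_{j-1}-d_{j}=\E_{w}(2-a_{j}(x_{j},w))v_{y}(w)$, expanding the power gives $\E(2d_{j-1}-d_{j})^{2s}=\E PQ$. By (\ref{reg}), the reflection $a_{j}\mapsto2-a_{j}$ preserves inner products:
\[
\E_{w}\bigl(2-a_{j}(x,w)\bigr)\bigl(2-a_{j}(x',w)\bigr)=\E_{w}a_{j}(x,w)a_{j}(x',w).
\]
Therefore (\ref{mom2}), with $\ell=2$ and $\ell=2j-2$, yields
\begin{align*}
\E P^{2}&=\E_{x,x'}\bigl(\E_{w}a_{j}(x,w)a_{j}(x',w)\bigr)^{2s}\leq e^{2L},\\
\E Q^{2}&=\E_{y,y'}\bigl(\E_{w}v_{y}(w)v_{y'}(w)\bigr)^{2s}\leq e^{2L}.
\end{align*}
Thus $\E(2d_{j-1}-d_{j})^{2s}\leq e^{2L}$. By Markov's inequality, outside a set of measure at most $he^{-4L}\leq e^{-2L}/2$ we have, for all $j$,
\[
2d_{j-1}-d_{j}\leq e^{3L/s}\leq1+4L/s.
\]
This says that $1-d_{j}\leq2(1-d_{j-1})+4L/s$. It implies $1-d_{k-1}\leq2^{h+1}L/s\leq1/2$, and so $d_{k-1}^{s}\geq\exp(-2^{h+2}L)$. In view of (\ref{proj}),
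\begin{equation}
\E\,\one_{N}d_{k-1}^{s}\geq\exp\bigl(-(2^{h+2}+3)L\bigr).\label{low}
\end{equation}

\emph{Step 4: choosing the list.} Let $\w$ have law $\mu_{k}^{s}$, and put
\[
A_{j}(x_{j})=\prod_{i=1}^{s}a_{j}(x_{j},w_{i}),\qquad R(\w)=\E_{x}\one_{N}(x)\prod_{j<k}A_{j}(x_{j}).
\]
Then $\E R$ is the left side of (\ref{low}). Suppose that $x\in N$ and $A_{j}(x_{j})>0$ for all $j$. Then any two coordinates of $(x,w_{i})$ agree with those of some member of $M$. As $M$ is pairwise, $x\in M_{\w}$. Using the functions $f_{j}^{p}A_{j}$ in the definition of $\Lambda(M_{\w})$, and then (\ref{sup}), we get
\[
R(\w)\leq\Lambda(M_{\w})\prod_{j<k}\bigl(\E_{\pi}f_{j}^{p^{2}}A_{j}^{p}\bigr)^{1/p}\leq e^{(k-1)L}\Lambda(M_{\w})\prod_{j<k}\|A_{j}\|_{p}.
\]
Let $\ell=2k-2$. Expanding the power and applying (\ref{mom2}) with $b=ps$ gives
\[
\E_{\w}\|A_{j}\|_{p}^{p\ell}=\E_{y_{1},\ldots,y_{\ell}}\Bigl(\E_{w}\prod_{i\leq\ell}a_{j}(y_{i},w)^{p}\Bigr)^{s}\leq e^{2L}.
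\]
By H\"{o}lder's inequality, $\E_{\w}\prod_{j<k}\|A_{j}\|_{p}^{2}\leq e^{2L}$. Put $\beta=\exp(-2^{h+3}L)$. The Cauchy--Schwarz inequality and (\ref{low}) now give
\[
\bigl(\E_{\w}\Lambda(M_{\w})^{2}\bigr)^{1/2}\geq e^{-kL}\,\E R\geq\exp\bigl(-(2^{h+2}+h+3)L\bigr)\geq2\beta.
\]
Since $\Lambda(M_{\w})\leq1$, the event $\Lambda(M_{\w})\geq\beta$ has $\mu_{k}^{s}$-measure at least $\beta^{2}$. By (\ref{sup}), its uniform measure is at least $\beta^{2}e^{-qsL}\geq e^{-2qsL}$. The claim is proved.\hfill$\square$\medskip

Put $K=2^{h+3}$. Let $M$ be a pairwise set with $k\leq h$ coordinates and $\pi(M)\geq e^{-L}$, where $L\geq h$, and suppose that $s\geq K^{h}L$. Apply Claim \ref{cl1} successively with $L,KL,\ldots,K^{k-2}L$. If all these applications succeed, we are left with a subset of $U_{1}$ of density at least $\exp(-qK^{k-1}L)$. Hence
\[
\rho_{s}(M)\geq\exp\bigl(-2qsL(1+K+\cdots+K^{k-1})\bigr)\geq\exp\bigl(-(4K)^{h}Ls^{2}\bigr).
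\]
Since $\rho_{s}(M)$ is non-increasing in $s$, for every $s\geq1$ we obtain
\begin{equation}
\rho_{s}(M)\geq\exp\bigl(-O(L(s+L)^{2})\bigr).\label{pair}
\end{equation}

Now let $H$, $M$, $\alpha$ and $s$ be as in case (a), and let $I_{1},\ldots,I_{r-2}$ be the sets showing that $H$ is conical. Choose random lists of length $1$ for the coordinates in $I_{j+1}\cup\cdots\cup I_{r-2}$, and of length $s$ for the others. Let $\rho^{(j)}$ be the probability that their product lies in $M$.

Fixing the coordinates in $I_{1}\cup\cdots\cup I_{r-2}$ turns $M$ into a pairwise set. With probability at least $\alpha/2$, this set has density at least $\alpha/2$. So (\ref{pair}), with $L=h+\ln(2/\alpha)=O(\kappa)=O(s)$, gives $\rho^{(0)}\geq\exp(-O(\kappa s^{2}))$.

Next, condition on the lists outside $I_{j}$. Every edge has just one vertex in $I_{j}$. Thus the event defining $\rho^{(j)}$ is the intersection of $s$ independent copies of the event defining $\rho^{(j-1)}$, where the $i$th copy uses the $i$th entries of the lists in $I_{j}$. By convexity, $\rho^{(j)}\geq(\rho^{(j-1)})^{s}$. Hence $\rho_{s}(M)=\rho^{(r-2)}\geq\exp(-O(\kappa s^{r}))$.
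\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}, case (b)]
By case (a), we may assume that $r\geq3$. Put $U=U_{1}\times\cdots\times U_{h}$. Setting $M_{e}=U$ for the non-edges, we may also assume that $H$ is complete. Let $m=\binom{h}{r}$ and $\theta=(r-1)/(r+1)$. For a set of edges $D$, write $M_{D}=\bigcap_{e\in D}M_{e}$.

We first pass to a set on which the edges behave independently.

\begin{claim}
\label{cl2}There are numbers $g_{e}\in[0,1]$ and a set $P\subset U$, which is an intersection of sets depending on $r-1$ coordinates each, such that $\pi(P)$ is at least a positive function of $h$ and $\alpha$, the number $a=\pi(M\mid P)$ is at least $\alpha/2$, and
\[
\Bigl|\pi(M_{D}\mid P)-\prod_{e\in D}g_{e}\Bigr|\leq a/2\qquad\text{for every set of edges }D.
\]
\end{claim}

\emph{Proof} A \emph{system} $\mathcal{P}$ consists of a partition of $\prod_{i\in f}U_{i}$ for every $(r-1)$-set $f\subset[h]$. Together these partitions divide $U$ into $|\mathcal{P}|$ \emph{cells}. Let $g_{e}$ be the conditional expectation of $\one_{M_{e}}$ given the partitions with $f\subset e$. It depends only on the coordinates in $e$ and is constant on cells. The \emph{energy} $\sum_{e}\E_{\pi}g_{e}^{2}$ lies in $[0,m]$ and does not decrease under refinement.

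Call the system \emph{$\varepsilon$-regular} if
\[
\Bigl|\E_{\pi}(\one_{M_{e}}-g_{e})\prod_{f\subset e}\varphi_{f}\Bigr|\leq\varepsilon
\]
for all edges $e$ and all $[0,1]$-valued functions $\varphi_{f}$ of the coordinates in $f$. If this fails, then by multilinearity it fails for some indicator functions. Refining by them raises the energy by at least $\varepsilon^{2}$. So every system has an $\varepsilon$-regular refinement with at most $2^{rm/\varepsilon^{2}}$ times as many cells.

Put $\eta=2^{-m}\alpha/8$. Start with the trivial system, and repeatedly replace $\mathcal{P}$ by such a refinement $\mathcal{P}'$ with $\varepsilon=\eta/(2m|\mathcal{P}|)$. One of the first $\lceil4m^{3}/\eta^{2}\rceil$ steps raises the energy by at most $(\eta/2m)^{2}$. Fix this step, and let $g_{e}$ and $g_{e}'$ correspond to $\mathcal{P}$ and $\mathcal{P}'$. Then $|\mathcal{P}|$ is bounded in terms of $h$ and $\alpha$, and $\E_{\pi}|g_{e}'-g_{e}|\leq\eta/(2m)$.

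For a cell $P$ of $\mathcal{P}$, replace the factors $\one_{M_{e}}$ in $\E_{\pi}\one_{P}\prod_{e\in D}\one_{M_{e}}$ by $g_{e}'$, one at a time. Once the coordinates outside $e$ are fixed, the other factors form a product $\prod_{f\subset e}\varphi_{f}$, so each replacement changes the mean by at most $\varepsilon$. Then replace each $g_{e}'$ by $g_{e}$. Summing over the cells, we get
\[
\sum_{P}\pi(P)\Bigl|\pi(M_{D}\mid P)-\prod_{e\in D}g_{e}(P)\Bigr|\leq m\varepsilon|\mathcal{P}|+\eta/2=\eta.
\]
Let $\Delta(P)$ be the sum of these absolute values over all $D$. Then
\[
\sum_{P}\pi(P)\bigl(\pi(M\mid P)-\alpha/2-2\Delta(P)\bigr)\geq\alpha/4.
\]
Cells with $\pi(P)<\alpha/(8|\mathcal{P}|)$ contribute at most $\alpha/8$ to this sum. Hence some other cell gives a positive term, and it has the required properties.\hfill$\square$\medskip

We next order the vertices. Let $g=\prod_{e}g_{e}$, so that $a/2\leq g\leq3a/2$, and give each edge $e$ the weight $\ln(1/g_{e})$. Relabel the vertices, starting from the last, so that $j$ has the least weighted degree in $H[\{1,\ldots,j\}]$. For $j\geq r$, let $e_{j}$ be a heaviest edge with largest vertex $j$, and let $D_{j}$ be the set of the other such edges. The weight of $D_{j}$ is at most
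\[
\frac{r}{j}\left(1-\binom{j-1}{r-1}^{-1}\right)\ln(1/g)\leq\theta\ln(1/g).
\]
Indeed, the coefficient on the left is $0$ for $j=r$, equals $\theta$ for $j=r+1$ and $j=r+2$, and is at most $r/(r+3)\leq\theta$ for larger $j$. By Claim \ref{cl2},
\begin{equation}
\pi(M_{H\setminus D_{j}}\mid P)\leq g^{1-\theta}+a/2\leq2a^{1-\theta}\leq4\alpha^{-\theta}a.\label{save}
\end{equation}
For $j<r$, put $D_{j}=\varnothing$ and interpret $M_{e_{j}}$ as $U$; then (\ref{save}) still holds.

Given independent uniform lists $X_{i}\in U_{i}^{s_{i}}$ and a position $u\in I=\prod_{i}[s_{i}]$, write $X(u)$ for the tuple at that position. For nonnegative functions $\psi_{u}$ we have
\begin{equation}
\E\prod_{u\in I}\psi_{u}(X(u))\leq\prod_{u\in I}\Bigl(\E\prod_{v\in I}\psi_{u}(X(v))\Bigr)^{1/|I|}.\label{hol}
\end{equation}
To see this, fix all lists except $X_{i}$. The mean over $X_{i}$ splits into $s_{i}$ factors, one for each entry, and we apply H\"{o}lder's inequality to these factors. Doing so for each $i$ in turn gives (\ref{hol}).

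For $0\leq j\leq h$ and $F:U\rightarrow\mathbb{R}$, take lists of length $s$ for $i\leq j$ and of length $1$ for $i>j$, and set
\[
Z_{j}(F)=\E\exp\Bigl(\frac{1}{|I|}\sum_{u\in I}F(X(u))\Bigr).
\]
Let $A=M\cap P$, and let $\nu$ be the uniform measure on $A$. The next claim lengthens one list while nearly preserving $\nu$.

\begin{claim}
\label{cl3}For every $j\in[h]$ there is a Markov kernel $T_{j}$ on $U$ such that $\nu T_{j}$ is within $1/(2h)$ of $\nu$ in total variation, and for all $F$,
\[
Z_{j-1}(T_{j}F)\leq\exp(O(\kappa s^{r}))\,Z_{j}(F).
\]
\end{claim}

\emph{Proof} Write points of $U$ as $(x,y)$, where $y$ is the $j$th coordinate. Let $B_{1}$ be the intersection of $P$ with all $M_{e}$ such that $\max e\neq j$. Let $B_{2}=M_{e_{j}}$ and $B_{3}=M_{D_{j}}$. Put $A_{0}=U$ and $A_{k}=A_{k-1}\cap B_{k}$, so that $A_{2}=P\cap M_{H\setminus D_{j}}$ and $A_{3}=A$. Define
\[
S_{3}=s,\qquad S_{k-1}=S_{k}\left\lceil6h|A_{k-1}|/|A|\right\rceil\quad(k=3,2,1).
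\]
By (\ref{save}) and Claim \ref{cl2}, we have $S_{2}=O(\alpha^{-\theta}s)$ and $S_{1}=O(S_{2}/\alpha)$, and $S_{0}/s$ is bounded in terms of $h$ and $\alpha$.

The kernel $T_{j}$ keeps $x$ and resamples $y$ as follows. Take a uniform list in $U_{j}^{S_{0}}$ and shorten it in three rounds. In round $k$, keep the first $S_{k}$ entries $y$ with $(x,y)\in B_{k}$. If there are too few of them, the round \emph{fails}, and we keep the first $S_{k}$ entries instead. Finally, output a uniformly chosen entry of the remaining list.

Let $A_{k}(x)=\{y:(x,y)\in A_{k}\}$. Given $x$, and given that rounds $1,\ldots,k$ do not fail, the entries kept in round $k$ are independent and uniform on $A_{k}(x)$. Collecting $S_{k}$ members of $A_{k}(x)$ by sampling from $A_{k-1}(x)$ takes $S_{k}|A_{k-1}(x)|/|A_{k}(x)|$ trials on average. So, by Markov's inequality, if we start from $\nu$, round $k$ is the first to fail with probability at most
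\[
\sum_{x:A(x)\neq\varnothing}\frac{|A(x)|}{|A|}\cdot\frac{S_{k}|A_{k-1}(x)|}{S_{k-1}|A_{k}(x)|}\leq\frac{S_{k}|A_{k-1}|}{S_{k-1}|A|}\leq\frac{1}{6h}.
\]
When no round fails, the output is uniform on $A(x)$. This proves the assertion about $\nu T_{j}$.

For a list $Y\in U_{j}^{S_{k-1}}$, let $\sigma_{k}(x,Y)$ be the set of indices kept in round $k$. Define
\[
\Phi_{3}(x,Y)=\frac{1}{s}\sum_{i=1}^{s}F(x,y_{i}),\qquad\Phi_{k-1}(x,Y)=\Phi_{k}\bigl(x,Y_{\sigma_{k}(x,Y)}\bigr).
\]
Thus $(T_{j}F)(x,y)=\E_{Y}\Phi_{0}(x,Y)$. Let $X$ consist of uniform lists of length $s$ for $i<j$ and of length $1$ for $i>j$, with position set $I$. For an independent uniform $Y\in U_{j}^{S_{k}}$, put
\[
W_{k}=\E\exp\Bigl(\frac{1}{|I|}\sum_{u\in I}\Phi_{k}(X(u),Y)\Bigr).
\]
Then $W_{3}=Z_{j}(F)$, and $W_{0}\geq Z_{j-1}(T_{j}F)$ by Jensen's inequality.

Let $Q_{k}$ be the number of possible families $(\sigma_{k}(X(u),Y))_{u\in I}$. Summing over these families $(\sigma_{u})$, we obtain
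\[
W_{k-1}\leq\sum_{(\sigma_{u})}\E\prod_{u\in I}\exp\bigl(\Phi_{k}(X(u),Y_{\sigma_{u}})/|I|\bigr)\leq Q_{k}W_{k}.
\]
The last step is (\ref{hol}), with the whole of $Y$ regarded as one coordinate having a list of length $1$. It uses that $Y_{\sigma}$ is uniform for every fixed $\sigma$.

It remains to bound the numbers $Q_{k}$. The choices in round 1 are determined by one bit for each constraint defining $B_{1}$ and each choice of positions in its coordinates. An edge avoiding $j$ needs at most $s^{r}$ bits. An edge containing $j$ and a larger vertex needs at most $S_{0}s^{r-2}$ bits, and so does each of the $\binom{h}{r-1}$ constraints defining $P$. As $s$ is large, $\ln Q_{1}=O(s^{r})$.

The choice in round 2 depends on $u$ only through its $r-1$ coordinates in $e_{j}$. Hence
\[
\ln Q_{2}\leq s^{r-1}\ln\binom{S_{1}}{S_{2}}\leq s^{r-1}S_{2}\bigl(1+\ln(S_{1}/S_{2})\bigr)=O(\kappa s^{r}).
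\]
The choices in round 3 are determined by at most $ms^{r-1}S_{2}=O(\kappa s^{r})$ bits. The claim is proved.\hfill$\square$\medskip

Markov kernels do not increase total variation distance, so $\nu T_{1}\cdots T_{h}$ gives $M$ measure at least $1/2$. For $\lambda>0$, Claim \ref{cl3} and Jensen's inequality give
\[
\exp(O(\kappa s^{r}))\,Z_{h}(\lambda\one_{M})\geq Z_{0}(\lambda T_{1}\cdots T_{h}\one_{M})\geq\pi(A)e^{\lambda/2}.
\]
Since $s$ is large, $\pi(A)\geq\exp(-s^{r})$. Thus $Z_{h}(\lambda\one_{M})>2^{ms^{r}}$ for some $\lambda=O(\kappa s^{r})$.

We finish as in \cite{Mub26}. The pattern $J=\{u\in[s]^{h}:X(u)\in M\}$ takes at most $2^{ms^{r}}$ values. Apply (\ref{hol}) with $\psi_{u}=\one_{M}$ for $u\in J$ and $\psi_{u}=1$ otherwise. It shows that each value $J$ has probability at most $\rho_{s}(M)^{|J|/s^{h}}$. Therefore
\[
2^{ms^{r}}<Z_{h}(\lambda\one_{M})\leq\sum_{J}\bigl(e^{\lambda}\rho_{s}(M)\bigr)^{|J|/s^{h}},
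\]
which forces $\rho_{s}(M)>e^{-\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Following \cite{Mub26}, we use lists of length $2s$. By Theorem \ref{th4}, $\rho_{2s}(M)\geq\tau^{s}$ for some $\tau=\exp(-O(\kappa s^{r-1}))\leq1$. As $\kappa\geq\ln2$, we can choose $C=C(H)$ so that $\tau\geq16hs\exp(-C\kappa s^{r-1})$. In particular, $\tau n\geq16hs$.

A list with fewer than $s$ distinct entries has at least $s$ entries that repeat earlier ones. So the probability that one of the first $h-1$ lists has fewer than $s$ distinct entries is at most
\[
h\binom{2s}{s}\left(\frac{2s}{n}\right)^{s}\leq\left(\frac{8hs}{n}\right)^{s}\leq\frac{\tau^{s}}{2}.
\]
Let $V_{h}$ be the set of elements of $U_{h}$ that extend every tuple from these $h-1$ lists to a member of $M$. Then $\rho_{2s}(M)=\E(|V_{h}|/n)^{2s}$. Hence there are $h-1$ lists, each with at least $s$ distinct entries, for which $(|V_{h}|/n)^{2s}\geq\tau^{s}/2$. For these lists,
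\[
|V_{h}|\geq\tau n/2\geq n\exp(-C\kappa s^{r-1}).
\]
Take $V_{i}$ to be any $s$ distinct entries of the $i$th list.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
Let $G$ be the given $r$-graph, and put $\alpha'=h^{-h}\alpha$. Color $V(G)$ at random with $h$ colors. For some coloring, at least $\alpha'n^{h}$ copies of $H$ send each vertex $i$ to a vertex of color $i$. These copies form an $H$-set $M\subset V(G)^{h}$.

Compute $\kappa$ from $\alpha'$, using case (a) for Theorem \ref{th1} and case (b) for Theorem \ref{th2}. Passing from $\alpha$ to $\alpha'$ changes $\kappa$ by a factor $O(1)$. With $C$ from Theorem \ref{th3}, put
\[
s'=\left\lfloor\left(\frac{\delta\ln n}{C\kappa}\right)^{1/(r-1)}\right\rfloor.
\]
If $c$ is small enough, then $s'\geq s$. In Theorem \ref{th1} we have $\delta\ln n\geq c^{-r}\ln^{r}(1/\alpha)$, which gives $s'\geq\ln(1/\alpha')$ for small $c$. In Theorem \ref{th2}, $s'$ is sufficiently large once $n_{0}$ is.

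Theorem \ref{th3} now provides $V_{1}\times\cdots\times V_{h}\subset M$ with $|V_{i}|=s'$ for $i<h$, and $|V_{h}|\geq n^{1-\delta}$. The sets $V_{i}$ have different colors, so they are disjoint, and they span the required blow-up of $H$.
\end{proof}

\end{document}
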